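\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lap}{\lessapprox}
\newcommand{\ep}{\epsilon}
\newcommand{\np}{\nabla_{\!\perp}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sS}{\mathsf S}
\newcommand{\sN}{\mathsf N}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Self-Similar Solutions and Failure of Asymptotic Completeness\\ in Weighted Spaces for the Maxwell-Schr\"odinger System}
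\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the modified wave operators of the Maxwell-Schr\"odinger system in space dimension 3 do not reach all smooth localized solutions. For every velocity $v$ slightly above the speed of light, we construct solutions with Schwartz wave function and arbitrarily small charge such that $t|u(t,vt+\sqrt t\,\xi)|$ converges to a nonzero profile. These solutions decay like $t^{-1}$ instead of $t^{-3/2}$. They have no asymptotic state with Fourier transform in $H^{1/2}$, whatever phase correction is allowed. The profile describes a soliton which is bound by its own Cherenkov wake and loses charge by tunnelling. We obtain it by a fixed point argument, and we obtain the solutions from it by a finite dimensional shooting argument followed by a correction from infinity.
\end{abstract}

\noindent MS Classification: Primary 35P25. Secondary 35B40, 35C06, 35Q40.

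\noindent Key words: Long range scattering, asymptotic completeness, Maxwell-Schr\"odinger system.

\section{Introduction}

We ask in this paper whether the scattering theory of the Maxwell-Schr\"odinger system (MS) in $\R^{3+1}$ accounts for all its smooth localized solutions. In the Lorenz gauge the system reads
\begin{equation}\label{MS}
i\partial_tu=-\tfrac12\Delta_Au+A_eu,\qquad \Box A_e=|u|^2,\qquad \Box A=J\equiv\Im\bar u\nabla_Au,\qquad \partial_tA_e+\nabla\cdot A=0,
\end{equation}
where $\nabla_A=\nabla-iA$, $\Delta_A=\nabla_A^2$ and $\Box=\partial_t^2-\Delta$. Our conclusions on the large time behaviour involve only $|u|$ and therefore hold in every gauge.

The Cauchy problem is globally well posed, in regular spaces by Nakamura and Wada \cite{NW} and in the energy space by Bejenaru and Tataru \cite{BT}. We use only the following consequence of \cite{NW}: Coulomb gauge data $(u,A,\partial_tA)$ in $H^\infty$ have a unique global solution, which stays in $H^\infty$ and can be transformed to the Lorenz gauge.

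The interaction has long range, and scattering theory has concentrated on the construction of solutions from their asymptotic states. This was done by Tsutsumi \cite{Ts} and Shimomura \cite{Sh} for small states, by Ginibre and Velo \cite{GV1,GV2,GV3} in increasing generality up to states of arbitrary size, and by Liu and Wada \cite{LW} in the Lorenz gauge. The solutions of \cite{GV3} satisfy $\|u(t)\|_\infty\le Ct^{-3/2}$ and
\begin{equation}\label{scat}
\lim_{t\to\infty}\big\|u(t)-t^{-3/2}e^{i\Phi(t,x)}w_+(x/t)\big\|_2=0,
\end{equation}
where $\Phi$ is real and $w_+\in H^5$ is given by the Fourier transform of the asymptotic state.

Asymptotic completeness is the converse statement, that every sufficiently smooth and localized solution behaves in this way. There are reasons to expect it, since the energy is positive and the Coulomb force is repulsive. If the magnetic field is dropped, \eqref{scat} holds for small data \cite{HN}, and by a recent theorem of Xie \cite{Xie} it holds with $w_+\in L^2$ for all data of finite energy and variance. The travelling waves of \cite{PS} concern a different system, without Coulomb self-interaction.

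We prove that completeness in this sense is false. There are solutions of \eqref{MS}, with data in the Schwartz class apart from the unavoidable Coulomb tail of the electric field, for which $t\|u(t)\|_\infty$ has a positive limit and \eqref{scat} fails for every $\Phi$ and every $w_+\in L^3\supset H^{1/2}$. The reason is that the Schr\"odinger equation allows velocities $|v|>1$, at which the magnetic attraction of parallel currents exceeds the electric repulsion.

Several ideas come from earlier work. The separation of amplitude and phase, with the low frequencies of the potential put into the phase, is taken from \cite{GV3}. Magnetic self-focusing goes back to Bennett \cite{Be}. The decelerating soliton with an Airy tail has a counterpart in the Raman effect in optical fibres \cite{Go,AKL}. Self-similar profiles made of a soliton and an exponentially small tail appear in the blow-up theory of slightly supercritical NLS equations \cite{MRS,BMR}, and finite codimensional stability of such profiles in homogeneous Sobolev spaces is proved in \cite{Li}. Our profile equation is nonlocal, nonradial and nonvariational, and has to be solved by other means.

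Section 2 explains the construction and states the result as Proposition \ref{main}. Section 3 contains preliminary estimates. The profile is constructed in Sections 4--6, and the solutions of \eqref{MS} in Sections 7 and 8.

\section{Heuristics and formal computations}

By rotation invariance we take $v=\sqrt{1+\delta}\,e_3$ with $\delta>0$. We use the variables
\[
y=x/t,\qquad \xi=\sqrt t\,(y-v),\qquad \tau=\ln t,\qquad \cD=\partial_\tau+\tfrac12\xi\cdot\nabla,
\]
so that $\cD=t\partial_t$ at fixed $y$. With gradients taken in $\xi$, we set
\begin{equation}\label{uW}
u=t^{-1}e^{ix^2/2t-i\varphi}W,\quad s=\nabla\varphi,\quad B=t^{1/2}A,\quad \rho=|W|^2,\quad j=\Im\overline W\nabla_{s+B}W .
\end{equation}
Then $|u|^2=t^{-2}\rho$ and $J=t^{-2}(y\rho+t^{-1/2}j)$. Let $\cG f=t\,\Box^{-1}(t^{-2}f)$, with the retarded inverse. For retarded potentials, \eqref{MS} becomes
\begin{gather}
i(\cD+\tfrac12)W=-\tfrac12\Delta_{s+B}W+(\cV+\cV'-\cD\varphi)W,\label{Weq}\\
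\cV=\cG\rho-y\cdot\cG(y\rho),\qquad \cV'=-t^{-1/2}y\cdot\cG j,\qquad B=t^{-1/2}\cG(y\rho+t^{-1/2}j).\label{pots}
\end{gather}
For any real potentials, \eqref{Weq} implies
\begin{equation}\label{cont}
(\cD+1)\rho=-\nabla\cdot j .
\end{equation}
In the variables $(t,y)$, Kirchhoff's formula reads
\begin{equation}\label{Kir}
\cG f(t,y)=t\int f\Big(\frac t{1+|\zeta|},\,y+|\zeta|y-\zeta\Big)\frac{d\zeta}{4\pi|\zeta|(1+|\zeta|)} .
\end{equation}
We write points of $\R^3$ as $(x_\perp,z)$, with $r=|x_\perp|$. When $t\to\infty$ at fixed $\xi$, the operator $\cG$ tends to the convolution with $K/2\pi$, where
\[
K=(z^2-\delta r^2)^{-1/2}\,\mathbf 1_{\{z<-\sqrt\delta\,r\}}
\]
is supported in the Mach cone. Since $1-v^2=-\delta$, we are led to the profile equation
\begin{equation}\label{prof}
(H_0+V)\cW=\mu\cW,\qquad \nabla V=g[\,|\cW|^2],
\end{equation}
where $\mu\in\R$, $H_0=-\frac12\Delta-\frac i2(\xi\cdot\nabla+1)$ and $g[\rho]=-\frac\delta{2\pi}K*\nabla\rho$. The interaction is attractive. We require $\nabla\cW\in L^2$, which excludes incoming waves.

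We solve \eqref{prof} for $\delta=L^{-1}e^{-2L}$ with $L$ large. Given $a,b>0$, put $p_0=2a/b$ and $\ell_0=4a/b^2$. Introduce a new space variable $x$ by $\xi=\sqrt b\,(x+\ell_0e_3)$, and a new unknown by $\cW=\mathrm{const}\cdot e^{-ip_0z}W(x)$. For a suitable constant, \eqref{prof} becomes
\begin{equation}\label{prof2}
(P_0+V)W=0,\quad \nabla V=-L^{-1}K*\nabla|W|^2,\quad P_0=-\tfrac12\Delta-\tfrac{ib}2(x\cdot\nabla+1)-az-E,
\end{equation}
with $E\in\R$.

For large $L$ one has $V\approx-\lambda(z)$, where $\lambda=\int|W|^2dx_\perp$. This is the focusing cubic equation in one dimension, with the soliton $\lambda_0=\cosh^{-2}z$ and $E=-1/2$. The terms of order $1/L$ confine the soliton transversally and exert a drag on it, which fixes the deceleration $a\approx a_0/L$. In the potential $-az$ the soliton leaks by tunnelling, at a rate of order $h$. Here
\begin{equation}\label{h}
a_0=6\zeta(3)/\pi^2,\qquad h=\exp(-2L/3a_0).
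\end{equation}
Self-similarity requires that the rate be equal to $b$, which fixes $b$. Since $3a_0/2=1.0961\ldots$, we have $h^{1.097}\le\sqrt\delta\le h^{1.096}$ for large $L$.

\begin{prop}\label{main}
There exists $\delta_0>0$ with the following property. Let $1<|v|^2<1+\delta_0$. Then \eqref{prof} has a smooth solution $\cW\ne0$ in $L^{18/5}\cap L^\infty$, and for every $\eta>0$ the system \eqref{MS} has a smooth global solution such that, for some $c,C,t_0>0$:

(1) At time $t_0$, the function $u$ and the magnetic field belong to $\mathcal S$, and $\|u\|_2\le\eta$. The electric field differs by an element of $\mathcal S$ from the Coulomb field of a density in $C_c^\infty$.

(2) For $18/5\le p\le\infty$ and $t\ge t_0$,
\[
\big\|\,t\,|u(t,vt+\sqrt t\,\cdot)|-|\cW|\,\big\|_p\le Ct^{-c}.
\]

(3) The measures $t^3|u(t,ty)|^2dy$ converge weakly to a measure $\nu$ supported in $|y-v|\le\eta$, and $\nu\{|y-v|\le\varrho\}\ge c\varrho$ for small $\varrho$.

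(4) There is no real $\Phi$ and no $w_+\in L^2\cap L^3$ for which \eqref{scat} holds.
\end{prop}

\begin{remark}
By (3), the velocities stay away from the unit sphere, so the obstruction is unrelated to the support condition of \cite{GV3}. We do not claim that the data are small in weighted norms, or that the solutions are stable. The result leaves open whether \eqref{scat} always holds with $w_+$ merely in $L^2$.
\end{remark}

In Section 4 we define trial potentials and study their ground states. In Section 5 we attach an outgoing tail to the ground state and estimate its flux. In Section 6 we invert the linear operator and solve \eqref{prof2} (Proposition \ref{profile}). In Section 7 we construct a solution of a regularized form of \eqref{Weq} which converges to the profile (Proposition \ref{shoot}). In Section 8 we correct it to an exact solution of \eqref{MS}.

\section{Notation and preliminary estimates}

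We fix a smooth radial nonincreasing function $\chi$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. In $L^pL^q$ and $L^p\dot H^\sigma$, the outer norm is in $z$ and the inner one in $x_\perp$. The norm of $\ell^qL^p$ is the $\ell^q$ norm of the $L^p$ norms on unit cubes. We put $X^l=\dot H^{2/3}\cap\dot H^l$, so that $X^2\subset L^{18/5}\cap L^2L^6\cap L^2L^\infty$. We denote by $Y$ the space of real gradient fields with norm
\[
\|g\|_Y=\|g\|_\infty+\|g\|_{L^\infty L^3}+\|\nabla g\|_{L^\infty L^2},
\]
and we put $[g]_R=\|\mathbf 1_{|x|\ge R}\,g\|_{L^\infty L^3}$. We often use $\|gW\|_2\le C\|g\|_{L^\infty L^3}\|W\|_{\dot H^{2/3}}$.

\begin{lemma}\label{kernel}
The following holds with constants polynomial in $1/\delta$.

(1) $\|\nabla K*f\|_{L^\infty\dot H^\sigma}\le C\|f\|_{L^1\dot H^\sigma}$ for $0\le\sigma<1$.

(2) For $p<2$, the $L^p$ norm of $K$ on the unit cube at $x$ is at most $C\la x\ra^{-1/2}\la z+\sqrt\delta r\ra^{-1/2}$. In particular $K\in\ell^qL^p$ for $q>4$.

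(3) The map $(W_1,W_2)\mapsto g=K*\nabla\Re\overline W_1W_2$ is bounded from $X^2\times X^2$ to $Y$ and compact in each argument, and $[g]_R\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
The function $K/2\pi$ is a fundamental solution of $\delta\partial_z^2-\Delta_\perp$, and (1) is the energy inequality. Part (2) is a direct computation. In two dimensions $\dot H^{2/3}\cdot\dot H^{2/3}\subset\dot H^{1/3}\subset L^3$, and moreover $\nabla(\overline W_1W_2)\in L^1L^2\cap\ell^{9/7}L^3$. So (1) and (2) give the bound in (3). The other two claims follow by density from the case $W_1\in C_c^\infty$. In that case Rellich's theorem applies, $g\in L^\infty L^2$ and $|g|\le C\la x\ra^{-1/2}$.
\end{proof}

For $g=\nabla V\in Y$ we put $V_L=\chi(D)V$ and $Sg=V-V_L$. The operator $S$ is a convolution with an integrable, rapidly decreasing kernel. We define
\[
\varphi_g(\xi)=2\int_0^1\big(V_L(\theta\xi)-V_L(0)\big)\frac{d\theta}\theta,\qquad s_g=\nabla\varphi_g,\qquad H_g=-\tfrac12\Delta_{s_g}-\tfrac i2(\xi\cdot\nabla+1)+Sg .
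\]
Then $e^{i\varphi_g}(H_0+V)e^{-i\varphi_g}=H_g+V_L(0)$.

\begin{lemma}\label{damp}
Let $g=\nabla V$, $\|g\|_Y\le A$ with $A\ge1$, $s=s_g$ and $G=|g|+|Sg|+|s|+|\nabla s|$.

(1) If $[g]_R\le AR^{-c}+A'$ for all $R$, with $0<c\le1/6$, then $[G]_R\le C(AR^{-c}+A')$.

(2) The equation $i\partial_\tau W=H_gW+F$ is well posed in $X^2$, and
\[
\|W(\tau)\|_{X^2}\le CA^C\Big(e^{-\tau/15}\|W(0)\|_{X^2}+\int_0^\tau e^{-(\tau-\tau')/15}\big(\|GW\|_2+\|F\|_{X^2}\big)d\tau'\Big).
\]

(3) The operator $H_0+V-i/4$ is self-adjoint on its maximal domain. If $w\in H^{-1}$ and $(H_0+V-\lambda)w\in L^2$ with $\Im\lambda>3/4$, then $w\in L^2$.
\end{lemma}

\begin{proof}
Part (1) follows from $[s]_R\le2\int_0^1\theta^{-2/3}[\nabla V_L]_{\theta R}\,d\theta$.

(2) After removing the dilation and subtracting the free evolution of the low frequencies, we have a Schr\"odinger equation in $H^2$ with a smooth bounded magnetic potential. This gives well-posedness. Let $\Xi=CA^3$ with $C$ large, and $n=\|\nabla_sW\|_2+\|\chi(D/\Xi)W\|_{\dot H^{2/3}}$. Then $n$ is equivalent to the norm of $X^1$ up to powers of $A$, and $\Xi^{-1/3}\|\nabla W\|_2$ is a small fraction of $n$.

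The group $e^{-i\tau H_0}$ multiplies the $\dot H^\sigma$ norm by $e^{-(2\sigma-1)\tau/4}$. Furthermore
\[
\nabla_sH_g=(H_g-\tfrac i2)\nabla_s+g,\qquad (H_g-H_0)W=i\nabla\cdot(sW)+\big(\tfrac12s^2-\tfrac i2\nabla\cdot s+Sg\big)W .
\]
The commutator of $\chi(D/\Xi)$ with the dilation contributes $O(\Xi^{-1/3}\|\nabla W\|_2)$. Hence
\[
\partial_\tau n\le-n/13+CA^C(\|GW\|_2+\|F\|_{X^1}).
\]
Using the first identity twice, and interpolation, we find that $n_2=\|\nabla_s^2W\|_2$ satisfies $\partial_\tau n_2\le-n_2/2+CA^C(n+\|F\|_{X^2})$. A linear combination gives the estimate.

(3) Conjugation by $e^{i\xi^2/4}$ gives $-\frac12\Delta-\frac18\xi^2+V$, to which the Faris-Lavine theorem \cite[Section X.5]{RS} applies. For the last claim, apply the resolvent bound to $(1-\alpha\Delta)^{-1/2}w$ and let $\alpha\to0$. The commutator with the dilation costs at most $1/2$ in $\Im\lambda$, and the commutator with $V$ is bounded by Friedrichs' lemma.
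\end{proof}

\begin{lemma}\label{stark}
For $a>0$, $E\in\R$ and compactly supported $f\in H^2$,
\[
\|\la z\ra^{-0.26}f\|_2\le Ca^{-1/2}\|\la z\ra^{0.26}(-\tfrac12\Delta-az-E)f\|_2 .
\]
\end{lemma}

\begin{proof}
Take the Fourier transform in $x_\perp$. The outgoing Green's function of the resulting Airy operator, with turning point $z_E$, is bounded by $Ca^{-1/2}|z-z_E|^{-1/4}|z'-z_E|^{-1/4}$. With the weights, it is Hilbert-Schmidt uniformly in $z_E$.
\end{proof}

\section{Trial potentials and the core of the profile}

In Sections 4--6 we work on \eqref{prof2}, and all functions are invariant under rotations about the $z$ axis. We choose successively large integers $N_1\ll N_2\ll N$, a small $\ep>0$, a large integer $k$, and finally a large $L$. Multiplicative constants may depend on everything but $L$. In exponents, $C$ is an absolute constant and $C'$ depends only on $N$. We write $A\lap B$ for $A\le h^{-C'\ep}B$.

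Put $M=h^{-\ep^3}$, $Z=h^{-N_1}$, $a_+=(a_0+\ep^3)/L$, $z_1=(1-5\ep^3)/2a_+$ and $z_c=z_1-2k$. The point $z_1$ lies just before the end of the tunnel. The Agmon weight $\phi(z)$ vanishes for $z\le\sqrt L$, is constant for $z\ge z_1$, and satisfies $\phi'=(2a_+(z_1-z))^{1/2}$ in between. Thus
\begin{equation}\label{agm}
h^{1/2}\le e^{-\phi(z_1)}\le M^Ch^{1/2},\qquad e^{\phi}\le e^{z_+}\le M^Ce^{3\phi/2}\quad(z\le z_1).
\end{equation}
We denote by $\chi_{<c}(z)$ a smooth cutoff equal to $1$ for $z\le c-1$ and to $0$ for $z\ge c$. We put $\chi_-=\chi_{<z_c-1}$, $\chi_+=1-\chi_-$ and $\chi_D=\chi_{<z_1-1}$. The tail will lie in the tube
\[
\cT=\{z_c-2\le z\le h^{-3N/\ep},\ r\le h^{-\ep}(z^{1/2}+hz)\}.
\]
To describe it we use
\[
\theta(z)=\min(\la z\ra^{1/2},1/b),\qquad \Lambda(z)=\la z/\ell_0\ra,\qquad f^*(x_\perp,z)=\sup_{0\le z'-z\le\Lambda(z)}|f(x_\perp,z')| .
\]
An interval $[z,z+\Lambda(z)]$ is called a cell. A pair $(\beta,z)$, with $\beta$ a multiindex, is called admissible if $|\beta|\le1$ or $z\ge z_c+|\beta|$. For the core we use $x'=x_\perp/\sqrt L$, the rescaled density $\tilde\rho(x',z)=L\rho(x_\perp,z)$, and the norm
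\[
\|\rho\|_\cB=\big\|\la x'\ra^2\sup_ze^{z_+}\la z\ra^2(|\tilde\rho|+|\partial_z\tilde\rho|)\big\|_{L^{1.02}(dx')} .
\]

A trial datum is a collection $(a,b,E_1,\rho_c,\rho_t,\rho_1,g_2)$ satisfying the following conditions. The constants $R_*$ and $C_*$ are fixed in Lemma \ref{core}.

\medskip\noindent(A0) $|aL-a_0|\le\ep^3$, \ $h^{1+\ep^2}\le b\le h^{1-\ep^2}$, \ $|E_1|\le h^{1/3}$.

\medskip\noindent(A1) $\rho_c\ge0$ is supported in $\{z\le z_c,\ |x|\le h^{-\ep}\}$, and $|\rho_c|+|\nabla\rho_c|\le h^{-\ep}e^{-2\phi}$. With $\lambda=\int\rho_c\,dx_\perp$,
\begin{equation}\label{A1}
\|\rho_c\|_\cB\le C_*,\quad \|\lambda-\lambda_0\|_2\le\ep^4,\quad \la\lambda,\lambda_0'\ra=0,\quad \int\lambda_0\,(\mathbf 1_{|x'|<R_*}-\tfrac12)\rho_c\,dx\ge0 .
\end{equation}

\noindent(A2) $\rho_t$ is supported in $\cT$, and $\|(\partial^\beta\rho_t)^*(\cdot,z)\|_{L^1\cap L^\infty}\le h^{1-\ep}\theta^{-1}\Lambda^{-|\beta|}$ for admissible $(\beta,z)$ with $|\beta|\le k$.

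\medskip\noindent(A3) $\rho_1$ is supported in $\cT\cap\{z\le2Z\}$, $\|\rho_1\|_{W^{1,\infty}}\le h^{N/2}$, and $\|g_2\|_Y\le h^N$.

\medskip
Let $V[\rho]=-L^{-1}K*\rho$. We write $V_c,V_t,V_1$ for the potentials of $\rho_c,\rho_t,\rho_1$, and $V_a=V_c+V_t+V_1$. All estimates are uniform in the trial datum. We put $D=\la z\ra+\sqrt\delta\,r$ and note that
\begin{equation}\label{wt}
\la h^2x\ra^{1/2}\le C(1+h^{0.45}D^{1/2}).
\end{equation}

\begin{lemma}\label{pot}
The potential $V_c$ is supported where $z\le z_c$ and $D\lap\la z\ra$. Furthermore
\begin{gather}
|V_c|+|\nabla V_c|\lap e^{-2\phi}D^{-1/2},\qquad |\np V_c|\le\frac{C\la z\ra^{1/2}e^{-z_+}}{Lr}\quad(r\ge2h^{-\ep}),\label{Vc}\\
|\partial^\beta V_t|\lap h\theta^{-1}\Lambda^{-|\beta|},\qquad |V_1|\lap h,\qquad |\nabla V_t|+|\nabla V_1|\lap hD^{-1/2},\label{Vt}
\end{gather}
where $(\beta,z)$ is admissible, $|\beta|\le k$, and $\theta,\Lambda$ are evaluated at $z_+$. The estimate
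\begin{equation}\label{Vfar}
|\np V|\lap h^{7/6}\la h^2x\ra^{-1/2}
\end{equation}
holds for $V=V_t+V_1$ if $|x|\ge h^{-2/3}$, and for $V=V_c$ if $D\ge h^{-3/2}$. Finally $\|\nabla V_a\|_Y\le h^{-C}$ and $[\nabla V_a]_R\le h^{-C}R^{-1/6}$.
\end{lemma}

\begin{proof}
All the densities are supported where $\sqrt\delta\,r\ll\Lambda(z)$. Let $f$ have such a support, with $\|f^*(\cdot,z)\|_{L^1\cap L^\infty}\le n(z)$, where $n$ varies by a bounded factor on cells. We integrate $K$ over each cell, and we use the $L^\infty$ norm for the resulting logarithmic singularity in $x_\perp$. With $d=\sqrt\delta\,r$, this gives
\begin{equation}\label{cell}
|K*f(x)|\lap\int_z^{2h^{-3N/\ep}}\frac{n(z')\,dz'}{\la z'-z\ra^{1/2}\la z'-z-d\ra^{1/2}} .
\end{equation}
For $\nabla\rho_t$ and $\nabla\rho_1$ we have $n\lap\min(h\la z'\ra^{-1/2},\la z'\ra^{-1})$, and for $\nabla\rho_c$ we have $n\lap e^{-2\phi}\la z'\ra^{-1}$. This proves \eqref{Vt} and the first part of \eqref{Vc}.

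By homogeneity, $\np K=-r^{-2}x_\perp\partial_z(zK)$. Hence, if $r$ is at least twice the transverse radius of the support of $f$,
\begin{equation}\label{hom}
|\np K*f|\le Cr^{-1}(|z|K)*|\partial_zf| .
\end{equation}
Together with $\|\rho_c\|_\cB\le C_*$, this gives the second part of \eqref{Vc}.

For \eqref{Vfar} we use \eqref{wt} and distinguish three cases.

If $D\le h^{-1/2}$, then $r\ge h^{-2/3}/2$. Split $\rho_t+\rho_1$ smoothly at height $h^{-1/2}$. The upper part contributes $h^{5/4}$ by \eqref{cell}. The lower part contributes $h\cdot h^{-1/2}/r$ by \eqref{hom} and \eqref{cell}.

If $h^{-1/2}\le D\le h^{-3/2}$, use \eqref{Vt}.

If $D\ge h^{-3/2}$, split any of the three densities smoothly between the heights $D/10$ and $D/5$. The upper part contributes $1/D$, and so does the lower part if $d\le D/5$. Otherwise the lower part contributes $\sqrt\delta\,D^{-1/2}$ by \eqref{hom}. Multiplied by $h^{0.45}D^{1/2}$, both are at most $h^{1.2}$.

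The densities and their gradients are $O(h^{-C})$ in $L^1L^2$, and $|\nabla V_a|\le h^{-C}\la x\ra^{-1/2}$. The last statement follows from Lemma \ref{kernel} by interpolation.
\end{proof}

Let $V_D=V_c+V_t+\chi_-V_1$, and let $H=-\frac12\Delta-az+V_D$ in $\{z<z_1\}$ with the Dirichlet condition. Let $E_0$ be its lowest eigenvalue and $U>0$ its ground state, with $\|U\|_2^2=2$. Their existence is part of the next lemma. We put
\[
E=E_0+E_1,\qquad f_0=\tfrac12\chi(2z/\sqrt L)\chi(x_\perp/L)U,\qquad \pi_0=\la f_0,\cdot\ra f_0 .
\]
Let $\psi_\lambda$ be the normalized ground state of $-\frac12\partial_z^2-\lambda$, and let $\sigma=\int\psi_\lambda^2\tilde\rho_c\,dz$. Let $\psi_\perp$ be the normalized ground state of $H_\perp=-\frac12\Delta_{x'}+\ln|\cdot|*\sigma$.

\begin{lemma}\label{ground}
One has $|V_c|\le Ce^{-z_+}$, $|E_0+\frac12|\le\ep^3$, $\la f_0,U\ra=1+O(e^{-c\sqrt L})$, and
\begin{equation}\label{coer}
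H+\pi_0-E-\tfrac12\phi'^2\ge cL^{-1}(-\Delta+\la az\ra)+c\la az\ra\mathbf 1_{r\ge h^{-1/4}} .
\end{equation}
Moreover $\|\chi_-U^2-2L^{-1}\psi_\lambda^2\psi_\perp^2\|_\cB\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $e^{z_+}\la z\ra^2(|f|+|f'|)\le1$ and
\[
I=\int_0^\infty f(z+d\cosh u)\,du=-\int_d^\infty f'(z+\zeta)\operatorname{arccosh}(\zeta/d)\,d\zeta .
\]
Then $I=f\ln_+(1/d)+O(e^{-z_+})$ for all $d$. For $d\le1$ we have $I=f\ln(1/d)-\mathcal Hf+O(d^{1/2})$, where $\mathcal Hf=\int_0^\infty f'(z+\zeta)\ln(2\zeta)\,d\zeta$. Now $V_c=-L^{-1}\int I\,dx''$, with $f=\tilde\rho_c(x'',\cdot)$ and $d=e^{-L}|x'-x''|$. Hence $|V_c|\le Ce^{-z_+}$ and, with $\vartheta=\min(L^{-1}\ln\la x'\ra,1)$,
\begin{align}
V_c&=-\lambda+\vartheta\lambda+O(1/L)&&\text{everywhere},\label{exp1}\\
V_c&=-\lambda+L^{-1}\big(\ln|\cdot|*_{x'}\tilde\rho_c+\mathcal H\lambda\big)+O(e^{-L/3})&&\text{for }r\le2h^{-\ep}.\label{exp2}
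\end{align}

For $\iota=0,1$ let $\ell_\iota=-\frac12\partial_z^2-\lambda-az-\frac\iota2\phi'^2$ on $z<z_1$. We have $-az-\frac12\phi'^2\ge-\frac12+\frac52\ep^3$. By localization, $\ell_\iota$ therefore has a simple lowest eigenvalue $e_\iota=-\frac12+O(\ep^4)$, with a gap at least $\ep^3$ and eigenfunction $\psi_\lambda+o(1)$. Also $e_1-e_0=O(e^{-c\sqrt L})$.

Let $\Pi_\iota$ be the eigenprojection. Since $\lambda\ge0$ and $\la\psi_\lambda,\lambda\psi_\lambda\ra\ge c$, the expansion \eqref{exp1} gives
\begin{equation}\label{two}
L\big(H-\tfrac\iota2\phi'^2-e_\iota\big)\ge cL(1-\Pi_\iota)-\tfrac12\Delta_{x'}+cL\vartheta-C .
\end{equation}
Consider any sequence of data with $L\to\infty$. By the bound in $\cB$, the terms of \eqref{exp2} converge locally uniformly along a subsequence. By \eqref{two}, normalized functions on which the form is bounded are precompact in $L^2(dx'dz)$, and their limits are products of $\psi_\lambda$ with a function of $x'$. On such products the form tends to that of $H_\perp+\la\psi_\lambda^2,\mathcal H\lambda\ra$.

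The min-max principle now shows that $H-\frac\iota2\phi'^2$ has lowest eigenvalue $E_0+o(1/L)$, a gap at least $c/L$, and rescaled ground state $\psi_\lambda\psi_\perp+o(1)$. The left-hand side of \eqref{coer} is therefore at least $c/L$. Convex combinations with \eqref{two} and with $H\ge-\frac12\Delta+a|z|-C$ give \eqref{coer}.

Let $\tilde U=\sqrt L\,U$, as a function of $(x',z)$. Agmon's estimate bounds $e^{0.64|z|}\tilde U$ in $L^2$, and hence $e^{0.6|z|}\tilde U$ in $L^2_{x'}H^2_z$. With \eqref{two}, it also bounds $e^{|x'|}\tilde U$ in $H^1_{x'}L^2_z$. By interpolation in $z$, the supremum in the definition of $\|U^2\|_\cB$ is at most
\[
C\|e^{0.6|z|}\tilde U\|_{H^2_z}^{1.9}\,\|\tilde U\|_{L^2_z}^{0.1}.
\]
We apply the bilinear form of this inequality to $\tilde U\pm\sqrt2\psi_\lambda\psi_\perp$, followed by H\"older's inequality in $x'$. Convergence in $L^2$ then implies convergence in $\cB$.
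\end{proof}

\begin{lemma}\label{core}
One can fix $R_*$ and $C_*$ so that the following holds. Let $\rho\ge0$ be supported in $|x|\le M^{C'}$, and let $\|\rho-\chi_-U^2\|_\cB=o(1/L)$. Then there is a unique small $z_*$ such that $\rho(\cdot+z_*e_3)$ satisfies \eqref{A1}. If this translate is equal to $\rho_c$, then
\begin{equation}\label{drag}
2(a-a_0/L)=(\|\lambda_0'\|_2^2+o(1))z_*+o(1/L).
\end{equation}
\end{lemma}

\begin{proof}
Let $Q=\lambda_0^{1/2}$, $L_-=-\frac12\partial_z^2+\frac12-Q^2$ and $L_+=L_--2Q^2$. The map $\lambda\mapsto2\psi_\lambda^2$ is smooth near its fixed point $\lambda_0$ in $L^2$. Its derivative there is $2QL_-^{-1}\Pi Q$, where $\Pi$ projects on $Q^\perp$. This is a compact nonnegative operator. By \cite{We}, $L_+\ge0$ on $Q^\perp$, with equality only on multiples of $Q'$. So the derivative fixes $\lambda_0'$ and has norm less than $1$ on the orthogonal complement.

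We define $z_*$ by the third condition in \eqref{A1} and the implicit function theorem. By Lemma \ref{ground}, the line density of the translate is within $q\|\lambda-\lambda_0\|_2+o(1)$ of $\lambda_0$, with $q<1$. This gives the second condition.

The potential of $H_\perp$ is radial, with derivative $m(|x'|)/|x'|$, where $m(R)=\int_{|x'|<R}\sigma$. Hence $\psi_\perp$ is radially decreasing. By \eqref{A1} and $\int\lambda_0^2=4/3$, we have $1/4\le m(R_*)\le m(\infty)\le1$. Comparison with the Dirichlet problem in the disc shows that the potential minus the eigenvalue is at least $\frac14\ln(|x'|/R_*)-3R_*^{-2}$ for $|x'|\ge R_*$. So $\psi_\perp^2$ has mass $O(R_*^{-2})$ outside $1.1R_*$. By monotonicity it has mass more than $3/4$ inside $R_*$, once $R_*$ is large. This gives the fourth condition.

The same lower bound and the virial identity bound $e^{|x'|}\psi_\perp$ in $L^2$ and $\psi_\perp$ in $H^1$ in terms of $R_*$ alone. The weighted norms of $\psi_\lambda$ are bounded by absolute constants. This gives the first condition for large $C_*$.

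If the translate is $\rho_c$, then $\lambda\to\lambda_0$ in $L^2$, hence in $H^1$ by Lemma \ref{ground}, and $z_*\to0$. Multiplying the equation for $U$ by $\partial_zU$ gives $\int(\partial_zV_D-a)U^2=O(h^{1/2})$. Thus
\[
2a=-\int V_c\,\partial_z\rho_c(\cdot-z_*e_3)\,dx+o(1/L).
\]
We insert \eqref{exp2}. The first term gives $(\|\lambda_0'\|_2^2+o(1))z_*$. The second gives $O(|z_*|/L)$, because its kernel is symmetric and local in $z$. The third gives $L^{-1}(\frac\pi2\la\lambda_0,|\partial_z|\lambda_0\ra+o(1))$. Finally
\[
\frac\pi2\la\lambda_0,|\partial_z|\lambda_0\ra=\frac12\int_0^\infty\frac{\pi^2p^3\,dp}{\sinh^2(\pi p/2)}=\frac{12\zeta(3)}{\pi^2}=2a_0 .\qedhere
\]
\end{proof}

\section{Approximate solution and tunnelling estimates}

Let $\nabla V_2=g_2$. We regard $V_a/b$ and $V_2/b$ as functions of $\xi=\sqrt b(x+\ell_0e_3)$, and we denote by $\varphi_a,\varphi_2$ the phases which Section 3 associates with them. We normalize $V_2$ so that its low frequency part vanishes at $\xi=0$. Then $|V_2|\le h^{N-C}\la x\ra$. We put
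\begin{gather*}
\omega_0=\min\big(1,(2\ell_0/|x+\ell_0e_3|)^{1/2+\ep}\big),\\
\|F\|_X=\|e^{i(\varphi_a+\varphi_2-p_0z)}F\|_{X^2},\qquad \|F\|_\cX=\|\omega_0F\|_2+\|F\|_X .
\end{gather*}
Note that $\|F\|_\cX\le h^{-C}\|F\|_{H^2}$.

The classical trajectory of $P_0$ which starts at $z_1$ with zero momentum is
\[
p(\tau)=p_0(1-\Lambda_\tau^{-1}),\qquad z(\tau)=z_1\Lambda_\tau+\ell_0(\cosh(b\tau/2)-1),\qquad \Lambda_\tau=e^{b\tau/2}.
\]
Let $\theta_\tau=\min(1+\tau,1/b)$. Up to powers of $L$, the quantities $\theta_\tau,\Lambda_\tau$ are comparable with $\theta,\Lambda$ at $z(\tau)$. We define a phase $\Sigma(z)$ by $\Sigma=0$ for $z\le z_1$ and $\Sigma'=(1-\chi_{<z_1+1})p(\tau)$ at $z=z(\tau)$. Thus $|\Sigma'-p_0|\le Cp_0/\Lambda$ for $z\ge0$.

We say that $w$ is a tail of size $\alpha$ if $A=(\partial^\beta(e^{-i\Sigma}w))^*(\cdot,z)$ satisfies
\begin{equation}\label{tail}
\|A\|_2+\Lambda\|A\|_\infty\le M^{C'}\alpha\,\theta^{-1/2}\Lambda^{-|\beta|}
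\end{equation}
for admissible $(\beta,z)$ with $|\beta|\le k+1$ and $z\ge z_c-2$.

\begin{lemma}\label{packet}
Let $V_p=(1-\chi_{<z_1-4})V_t$. Let $\|f\|_{H^k}\le1$, with $f$ supported in $|z-z_1|\le2$, $r\le M'$, where $M\le M'\le M^{C'}$. Then there is a smooth $w$, supported in $\cT\cup\{|x|\le M'^5\}$, such that
\[
\|e^{-i\varphi_2}((P_0+V_p)w-f)\|_\cX\le h^N
\]
and \eqref{tail} holds with $\alpha=1$ for all $z$ and all $|\beta|\le k+2$.
\end{lemma}

\begin{proof}
In this proof $y=(x-z(\tau)e_3)/\Lambda_\tau$ and $\chi_\tau=\chi(y/MM'\theta_\tau)$. Define $\tau_*$ by $\Lambda_{\tau_*}=h^{-2N/\ep}$. We solve $i\partial_\tau\psi=(P_0+\chi_\tau V_p)\psi$, $\psi(0)=f$, on $[0,\tau_*]$. Then
\begin{equation}\label{psi}
\psi=\Lambda_\tau^{-1}\exp\Big(ip(\tau)z-i\int_0^\tau(\tfrac12p^2-E)\Big)g(\tau,y),\qquad i\partial_\tau g=-\tfrac12\Lambda_\tau^{-2}\Delta g+\chi_\tau V_pg .
\end{equation}
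On the support of $\chi_\tau$, either $\tau\le M^{C'}$ or $z$ is comparable with $z(\tau)$. By \eqref{Vt}, the $C^k_y$ norm of $\chi_\tau V_p$ is $\lap h/\theta_\tau$, and its time integral is less than $1$. Since $\int_0^\tau\Lambda_{\tau'}^{-2}d\tau'\le\theta_\tau$, commutation with derivatives and weights gives
\begin{equation}\label{gw}
\big\|(y_3/\theta_\tau)^{l}(|y_\perp|/M'\theta_\tau)^{l'}\partial^\beta g\big\|_2\le C\qquad(l+l'+|\beta|\le k).
\end{equation}
Define $\psi^\flat$ by replacing $g$ with $g^\flat=\chi_\tau\,\chi(-i\nabla/M)g$ in \eqref{psi}, and put $w=i\int_0^{\tau_*}\psi^\flat d\tau$. It has the stated support.

By \eqref{gw}, each cutoff produces an error $O(M^{-k+C})$, multiplied by a power of $1/h$ which does not depend on $k$. For large $k$ we therefore have
\[
(P_0+V_p)w=f-\psi^\flat(\tau_*)+O_{H^2}(h^{2N}).
\]
The function $F=e^{-ip_0z}\psi^\flat(\tau_*)$ is supported where $|x|\sim\ell_0\Lambda_{\tau_*}$, and $\|\nabla^lF\|_2\le h^{-C}\Lambda_{\tau_*}^{1/2-l}$ for $l\le2$. Hence $\|\omega_0F\|_2\le h^{-C}\Lambda_{\tau_*}^{-\ep}$. Lemmas \ref{damp}(1) and \ref{pot} give $\|\nabla(e^{i\varphi_a}F)\|_{H^1}\le h^{-C}\Lambda_{\tau_*}^{-1/3}$. By interpolation, $\|e^{i\varphi_a}F\|_{X^2}\le h^{-C}\Lambda_{\tau_*}^{-1/18}$. This proves the error estimate.

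On the support of $\chi_\tau$ we have $\Lambda_\tau|p(\tau)-\Sigma'(z)|\le L^C\la y_3/\theta_\tau\ra$, and $\Lambda^l\partial_z^l\Sigma$ is bounded by a power of $L$ for $l\ge2$. Thus
\[
\Lambda^{|\beta|}\|\partial^\beta(e^{-i\Sigma}w)(\cdot,z)\|_2\le M\int\|G(\tau,\cdot,y_3(\tau))\|_{L^2(dy_\perp)}\,d\tau,
\]
where $G$ collects the functions $(y_3/\theta_\tau)^l\partial^{\beta'}g^\flat$ with $l+|\beta'|\le|\beta|$. For $|\beta|\le k+5$, the bound \eqref{gw} and the cutoffs give $\|G\|_2+\|\partial_\tau G\|_2\le M^{C'}$.

At fixed $z$ only a time interval $I$ of length $M^{C'}$ contributes, and on it $|dy_3/d\tau|\ge ca\theta_\tau$ for $\tau\ge1$. We use the Schwarz inequality and take $y_3$ as the variable of integration. The integral is then at most
\[
M^{C'}\theta^{-1/2}\big\|\sup_{\tau\in I}\|G\|_{L^2(dy_\perp)}\big\|_{L^2(dy_3)}\le M^{C'}\theta^{-1/2}.
\]
For $\tau\le1$ we use the Sobolev inequality in $y_3$ instead. Sobolev inequalities at scale $\Lambda$ now give \eqref{tail}.
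\end{proof}

\begin{prop}\label{approx}
There is a function $W_a$, supported in $\cT\cup\{|x|\le M^{C'}\}$ and depending continuously on the trial datum, with the following properties.

(1) $\|e^{-i\varphi_2}((P_0+V_D+\pi_0)W_a-f_0)\|_\cX\le h^N$ and $\|e^{-ip_0z}W_a\|_{X^3}\le h^{-C}$.

(2) $W_a$ is a tail of size $h^{1/2}$. For $z\le z_c$, together with first derivatives, $U=O(Me^{-\phi})$ and
\[
W_a=U/\la f_0,U\ra+O(h^{1/4}e^{-\phi})+O(M^{C'}h^{1/2}).
\]

(3) The number $\kappa_a=1-\la f_0,W_a\ra$ satisfies $\Re\kappa_a=-2E_1+o(h^{1/3})$ and
\[
2\Im\kappa_a=(1+o(1))b-\mathcal F,\qquad M^{-C'}h\le\mathcal F\le M^{C'}h .
\]
\end{prop}

\begin{proof}
Let $R_\Omega$ be the inverse of $P_0+V_D+\pi_0$ with the Dirichlet condition in $\Omega=\{z<z_1,\ |x|<h^{-1/10}\}$. The dilation term is a small form perturbation there. By \eqref{coer}, $R_\Omega$ exists and $e^\phi R_\Omega e^{-\phi}$ is $O(L)$ on $L^2$. This remains true with an additional weight $e^{d(x)/L^2}$, if $|\nabla d|\le1$ and $d$ vanishes on the support of $f_0$.

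Let $|F|_l$ be the supremum of $e^\phi|\partial^\beta F|$ over admissible $(\beta,z)$ with $|\beta|\le l$ and $z\le z_1-1$. Let $F$ be supported in $\{z\le z_1-4,\ |x|\le M'\}$, and put $w'=\chi_D\,\chi(x/MM')R_\Omega F$. The potential $V_D$ is bounded and coincides with $V_t$ for $z\ge z_c$. Interior elliptic regularity gains one derivative each time the domain is shortened by one unit. So, by \eqref{agm} and \eqref{Vt},
\[
|w'|_{k+1}\le M^{C'}|F|_k,\qquad (P_0+V_D+\pi_0)w'=F-f+O_{H^2}(h^{2N}|F|_k).
\]
Here $f$ comes from the commutator with $\chi_D$, and $\|f\|_{H^k}\le M^{C'}h^{1/2}|F|_k$.

Lemma \ref{packet} associates a function $w$ with $f$. Up to the errors already estimated, $w'+w$ solves the equation with right-hand side $F-F'$, where $F'=-(V_D-V_p+\pi_0)w$. This source is of the same type as $F$, with a larger $M'$, and $|F'|_k\lap h^{1/2}|F|_k$.

We start from $F=f_0$, repeat this step $3N$ times, and let $W_a$ be the sum of the functions $w'+w$. Since $(H+\pi_0-E_0)U=\la f_0,U\ra f_0$, the first $w'$ is $U/\la f_0,U\ra+O(h^{1/4}e^{-\phi})$ for $z\le z_c$. This proves (1) and (2). Testing the equation for $R_\Omega f_0$ against $U$ gives $\kappa_a=-2E_1+o(h^{1/3})$.

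Let $z_2=h^{-1/100}$. In $z\le z_2$ we have $(P_0+V_D)W_a=\kappa_af_0+O(h^{N-C})$. We multiply by $\overline W_a$, integrate and take the imaginary part. This gives
\[
2\Im\kappa_a=\frac b2\int_{z<z_2}|W_a|^2-\mathcal F+O(h^{N-C}),\qquad \mathcal F=\int_{z=z_2}\Big(\Im\overline W_a\partial_zW_a+\frac b2z|W_a|^2\Big)dx_\perp .
\]
The first integral is $2+o(1)$. Let $\alpha=z_2^{1/4}\|W_a(\cdot,z_2)\|_2$. By (2), $\alpha\le M^{C'}h^{1/2}$ and
\[
\mathcal F=(1+o(1))\sqrt{2a}\,\alpha^2+O(M^{C'}hz_2^{-1/2}).
\]
It remains to prove that $\alpha\ge M^{-C'}h^{1/2}$.

We take the Fourier transform in $x_\perp$, at frequencies $|q|\le M^{-C'}$ so small that $\cos(q\cdot x_\perp)\ge1/2$ on the support of $V_cW_a$. We then test the equation on $z<z_2$ against
\[
\mathcal A(z)=\mathrm{Ai}\big((2a)^{1/3}(z_E-z)\big),\qquad z_E=(q^2/2-E)/a>z_1 .
\]
This function is bounded. It satisfies $0<\mathcal A\le M^Ch^{1/2}e^\phi$ for $z\le z_1$, and $\mathcal A\ge M^{-C}h^{1/2}$ for $|z|\le1$. Since $V_c\le0$ and $U>0$, the term $V_cU$ contributes at least $M^{-C}h^{1/2}$ in modulus. The terms $V_c(W_a-U/\la f_0,U\ra)$, $(V_D-V_c)W_a$ and $\kappa_af_0$, and the dilation term, contribute $O(h^{2/3})$. Hence
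\[
|\mathcal A\,\partial_z\widehat W_a-\mathcal A'\,\widehat W_a|\ge M^{-C}h^{1/2}\qquad\text{at }z=z_2 .
\]
At that point $|\mathcal A|\le L^Cz_2^{-1/4}$ and $|\mathcal A'|\le L^Cz_2^{1/4}$. Plancherel's theorem and (2) give $\alpha+M^{C'}h^{1/2}z_2^{-1/2}\ge M^{-C'}h^{1/2}$. The second term on the left is negligible for small $\ep$.
\end{proof}

\section{Solution of the profile equation}

Let $V=V_a+V_2$ and $P=P_0+V+\pi_0$. We put $R_1=h^{-0.47}$, $R_2=h^{-2/3}$, $D_1=h^{-3/2}$ and
\[
\omega=\frac{\chi_D\,\chi(D/D_1)\,e^{-\phi}}{b\max(r,R_1)} .
\]
For $W\in\cX$ we define
\begin{gather*}
\sA=\|\np W\|_2,\qquad \sB=p_0^{-1}\|(\partial_z-ip_0)W\|_2,\qquad \sC=\|\omega_0W\|_2,\qquad \|W\|_*=\sA+\sB+\sC,\\
\sD=\|\la z\ra^{-0.26}W\|_{L^2(|x|\le R_2)}+\|\la z\ra^{-1}\nabla W\|_{L^2(|x|\le R_2)},\\
\sS^2=L^{-1}\big(\|\nabla(\omega W)\|_2^2+\|\la az\ra^{1/2}\omega W\|_2^2\big)+\|\la az\ra^{1/2}\omega W\|^2_{L^2(r\ge R_1)},\\
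\sN(W)=\sA+L^{-1/4}\sS+h^{0.1}\sB+h^{0.11}\sC+h^{-0.04}\sD+h^{N_2}\|W\|_X .
\end{gather*}
The difficulty in inverting $P$ is that $V_c$ extends as a thin sheet up to $r\sim\delta^{-1/2}\gg1/b$, where it could guide waves. The quantity $\sS$ controls $W$ on that sheet.

\begin{prop}\label{lin}
For $F\in\cX$, the equation $PW=F$ has a unique solution in $\cX$, and
\begin{equation}\label{linest}
\sN(W)\lap h^{-1}\|F\|_*+h^{N_2-C}\|F\|_X .
\end{equation}
\end{prop}

\begin{proof}
We first prove \eqref{linest} for solutions $W\in\cX$ of $(P-i\eta)W=F$ with $0\le\eta\le b$. In Steps 2--6 we omit the contributions of $F$. After multiplication by the weights in $\sN$, they are all bounded by the right-hand side of \eqref{linest}. With $x_0=x+\ell_0e_3$ and $\check W=e^{-ip_0z}W$, the equation is
\begin{equation}\label{check}
\big(-\tfrac12\Delta-\tfrac{ib}2(x_0\cdot\nabla+1)+\tfrac12p_0^2-E+V-i\eta\big)\check W=e^{-ip_0z}(F-\pi_0W).
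\end{equation}

\emph{Step 1.} We apply Lemma \ref{damp} in the variable $\xi$. By Lemma \ref{pot} and (A3), $[G]_R\le h^{-C}(R^{-1/6}+h^N)$. Taking $R=h^{-C}$ we obtain $\|W\|_X\le h^{-C}(\sC+\|F\|_X)$. Also
\[
\|g_2W\|_2+\|W\nabla V_a\|_{L^2(|x|\ge h^{-7N_2})}\le h^2\sN .
\]
These two terms are negligible below. For $|x|\le h^{-7N_2}$ we have $\omega_0^{-1}\lap\la h^2x\ra^{1/2}$.

\emph{Step 2.} Multiply \eqref{check} by $\chi(x_0/2\ell_0)^2\overline{\check W}$ and take the real part. The term $\frac12p_0^2$ dominates, so that $\|W\|_{L^2(|x_0|\le2\ell_0)}\le Cp_0^{-1}\|\nabla\check W\|_2$. Next multiply by $\omega_0^2\overline{\check W}$ and take the imaginary part. In $|x_0|>2\ell_0$ the dilation term gives $-\frac12\ep b\,\omega_0^2|W|^2$, and the term with $\eta$ has the same sign. The Laplacian gives $O(\ell_0^{-1}\sC\|\nabla\check W\|_2)$. Hence
\[
\sC\le C(\sB+p_0^{-1}\sA).
\]

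\emph{Step 3.} Take the real part of $\la\omega^2W,PW\ra$. The weight $\omega$ is constant on the support of $f_0$, and $V-V_D$ is negligible on the support of $\omega$. So \eqref{coer} bounds the principal part from below by $c\sS^2$.

The terms $bz\partial_z$, and $bx_\perp\cdot\np$ in $r\le R_1$, contribute $o(\sS^2)$, since $bD_1^{1/2}$ and $bR_1$ are positive powers of $h$. In $r\ge R_1$ we have $br\omega\le1$, so that $bx_\perp\cdot\np$ contributes at most $\sS\sA$. The derivative of $\chi(D/D_1)$ gives $O(h\sC^2)$. The derivative of $\chi_D$ is supported where $e^{-\phi}\lap h^{1/2}$. There we use $\sD$ for $|x|\le R_2$ and $\sC$ otherwise. Therefore
\[
\sS\le C\sA+h^{-C'\ep}\big(h^{-0.03}\sD+h^{1/6}\sC\big).
\]

\emph{Step 4.} Apply Lemma \ref{stark} to $\chi(x/2R_2)e^{ibx^2/4}W$. The Gaussian factor turns the dilation term into the potential $-b^2x^2/8+ib/4$, which is $\lap h^{2/3}$ on the support.

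The local energy inequality gives $\|\nabla W\|_{L^2(|x|\le4R_2)}\lap R_2^{1/2}\sC$. So the commutator with the cutoff contributes $R_2^{-0.24}\sC$. The terms $V_cW$ and $\pi_0W$ contribute $bR_2\sS$, and the other potentials are $\lap h$. A second use of the local energy inequality bounds the gradient in $\sD$. Thus
\[
\sD\lap h^{0.16}\sC+h^{1/3}\sS .
\]

\emph{Step 5.} Differentiation of \eqref{check} changes the anti-self-adjoint part of the operator from $i(b/4-\eta)$ to $-i(b/4+\eta)$. By Lemma \ref{damp}(3),
\[
\tfrac12a\sB\le\|W\partial_zV\|_2+\|[\partial_z,\pi_0]W\|_2 .
\]
On the support of $V_c$ in $D\le D_1$, we have $e^{-\phi}\le b\delta^{-1/2}D\,\omega$ and $D\lap\la z\ra$. By \eqref{Vc}, this region contributes $b\delta^{-1/2}\sS$. The commutator is $\lap bR_1\sS$. For the other terms we use \eqref{wt}--\eqref{Vt}. Hence
\[
\sB\lap h^{-0.097}\sS+h^{0.45}\sC .
\]

\emph{Step 6.} In the same way,
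\[
\tfrac14b\,\sA^2\le\int|\np V|\,|W|\,|\np W|+|\la\np W,[\np,\pi_0]W\ra| .
\]
We estimate the right-hand side in four pieces.
\begin{itemize}
\item The commutator, and $V_c$ in $\{D\le D_1,\ r\le R_1\}$, give $\lap(bR_1)^2\sS^2$ by \eqref{Vc}.
\item $V_c$ in $\{D\le D_1,\ r\ge R_1\}$ gives at most $CL^{-1/2}b\,\sS\sA$, by the second part of \eqref{Vc}.
\item $V_t+V_1$ in $|x|\le R_2$ gives $\lap h\sD\sA$ by \eqref{Vt}.
\item The remaining terms give $\lap h^{7/6}\sC\sA$ by \eqref{Vfar}.
\end{itemize}
Therefore
\[
\sA^2\le CL^{-1/2}\sS\sA+h^{-C'\ep}\big(h^{0.06}\sS^2+\sD\sA+h^{1/6}\sC\sA\big).
\]

For small $\ep$, the six steps show that each term of $\sN$ is $o(\sN)$, up to the contributions of $F$. This proves \eqref{linest}.

For $\eta=b$ and $F\in H^2$, Lemma \ref{damp}(3) gives a solution in $L^2$, and shows after differentiation that it belongs to $H^2$. By density, $P-ib$ is invertible in $\cX$. Since \eqref{linest} is uniform in $\eta$, the Neumann series extends invertibility down to $\eta=0$.
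\end{proof}

Let $W_b=e^{-i\varphi_2}W_a$. A correction $q$ to $W_b$ changes the density in the tube, and thereby acts back on the tail. This is described by
\[
\rho_1(q)=2\chi_+\chi(z/Z)\Re\overline W_bq,\qquad Tq=\chi_+V[\rho_1(q)]\,W_b .
\]

\begin{lemma}\label{feed}
One has $\|Tq\|_*\lap h^{1.02}\sN(q)$ and $\|Tq\|_X\le(Z/h)^C\sN(q)$.
\end{lemma}

\begin{proof}
Let $w,w'$ be supported in $\cT\cap\{z\le2Z\}$ and satisfy \eqref{tail} with $\beta=0$ and $\alpha=1$. Divide the $z$ axis into cells, and consider the operator $q\mapsto w'K*(wq)$ from cell $j$ to cell $i$.

If the cells are not adjacent, the kernel is at most $C/|z_j-z_i|$, because $\sqrt\delta\,r\ll\Lambda$ in the tube. If they are adjacent or equal, the integral of the kernel in $z$ is logarithmic in the transverse distance, and we use Young's inequality in $z$ and the Hilbert-Schmidt norm in $x_\perp$. In both cases the $L^2$ operator norm is
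\[
\lap(\theta_i\theta_j)^{-1/2}\,\frac{(\Lambda_i\Lambda_j)^{1/2}}{|z_j-z_i|+\Lambda_j},
\]
and it vanishes for $j<i$. For $m=1$ or $m=\omega_0$, and $j\ge i$, we have $(m_i/m_j)(\theta_j/\theta_i)^{1/2}\lap(z_j/z_i)^{1/2}$. Schur's test with the weight $z^{-1/2}$ gives
\[
\|m\,w'K*(wq)\|_2\lap\|m\,\theta^{-1}q\|_{L^2(\cT)} .
\]

When applied to $W_b$, the operators $\np$ and $p_0^{-1}(\partial_z-ip_0)$ gain a factor $\Lambda^{-1}\le C\omega_0$. Thus $\|Tq\|_*$ is $\lap h$ times the norm $\|q\|_*$ computed in $\cT$ with the extra weight $\theta^{-1}$. In $|x|\le R_2$ that norm is $\lap\sD+(\sA\sD)^{1/2}$. Outside, $\theta^{-1}\lap h^{1/3}$. This proves the first estimate. The second follows from the first and from Lemma \ref{kernel}(1), which bound $Tq$ in $H^2$.
\end{proof}

\begin{prop}\label{profile}
For large $L$, the equation \eqref{prof} has a solution $\cW\ne0$. With $g_0=\nabla V$ and $W_0=e^{i\varphi_{g_0}}\cW$, one has $W_0\in X^l$ for all $l$, and for some $c>0$
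\begin{equation}\label{decay}
\|(1-\chi(\cdot/R))W_0\|_{X^2}\le CR^{-c}.
\end{equation}
\end{prop}

\begin{proof}
\emph{The map.} Given a trial datum, we solve
\begin{equation}\label{qeq}
Pq=f_0-(P-\chi_+V_1)W_b-Tq .
\end{equation}
Conjugation by $e^{i\varphi_2}$ replaces $V_2$ by a first order operator, of norm at most $h^{N-C}$ from $e^{ip_0z}X^3$ to $H^2$. By Proposition \ref{approx}(1), the inhomogeneous term in \eqref{qeq} is therefore $O(h^{N-C})$ in $\cX$. By Proposition \ref{lin} and Lemma \ref{feed}, and since $N_2\gg N_1$, the operator $P^{-1}T$ is a contraction for $\sN$. So $q$ exists, is unique, and satisfies $\sN(q)\le h^{N-C}$. Local elliptic regularity and $N\gg N_2$ give $|q|+|\nabla q|\le h^{2N/3}$ for $|x|\le3Z$.

Put $W=W_b+q$ and $\kappa=1-\la f_0,W\ra=\kappa_a+O(h^{N/2})$. Let $\chi_c=\chi_-\chi(x/M^{C'})$, where the second factor is $1$ on the support of $\chi_-W_a$. We write $|W|^2=\rho+\rho_t'+\rho_1'+\rho_2'$, with
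\begin{gather*}
\rho=\chi_c|W|^2,\qquad \rho_t'=\chi_+|W_a|^2,\qquad \rho_1'=\rho_1(q),\\
\rho_2'=2(1-\chi(z/Z))\Re\overline W_bq+(1-\chi_c)|q|^2 .
\end{gather*}
By Proposition \ref{approx}(2) and \eqref{agm}, Lemma \ref{core} applies to $\rho$, and $\rho_c'=\rho(\cdot+z_*e_3)$ satisfies (A1). The densities $\rho_t'$ and $\rho_1'$ satisfy (A2) and (A3).

Let $g_2'=-L^{-1}K*\nabla\rho_2'$. Consider the dyadic piece $z\sim R\ge Z$ of the first term of $\rho_2'$. There $|W_a|\le h^{-C}R^{-1}$ and $|\nabla(e^{-ip_0z}W_a)|\le h^{-C}R^{-2}$. Up to the factor $h^{-C}\sN(q)$, this piece is $O(R^\ep)$ in $L^1L^2$, and its gradient is $O(R^{-1/2})$ in $L^1L^2$ and $O(R^{-1/6})$ in $\ell^{9/7}L^{2+\ep}$. The last bound uses interpolation with $\|q\|_X$, which costs only $h^{-C'\ep}$. By Lemma \ref{kernel},
\[
\|g_2'\|_Y\le h^{N-C}Z^{-1/8}+h^{2N-2N_2-C}\le h^N .
\]
Finally, let $a'$, $b'$ and $E_1'$ be the points of the intervals in (A0) which are nearest to $a-z_*$, $b-\Im\kappa$ and $E_1+\Re\kappa$.

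\emph{The fixed point.} We use uniform convergence for $\rho_c$ and $\rho_1$, and weak $*$ convergence for $g_2$. Then (A0), (A1) and (A3) define a compact convex metrizable set. The norm in (A2) depends continuously on $(a,b)$. We therefore let $\rho_t$ range over a large ball in the corresponding H\"older norm, which contains all the $\rho_t'$ and is compact for the norm in (A2). Before applying the map, we retract $\rho_t$ radially onto the set (A2).

The resulting map is continuous. Indeed, along a convergent sequence of data, $V$, the phases and $W_a$ converge locally uniformly. Every weak limit of $q$ solves the limiting equation \eqref{qeq}, whose solution is unique. Then $q$ converges locally in $C^1$, and $\nabla\rho_2'$ converges weakly in $\ell^{9/7}L^3$. The Schauder-Tychonoff theorem gives a fixed point, at which the retraction is the identity.

At the fixed point, none of $a,b,E_1$ is an endpoint of its interval. For $a$ this follows from \eqref{drag}. For $b$ and $E_1$ it follows from Proposition \ref{approx}(3), since $M^{C'}\ll h^{-\ep^2}$. Hence $z_*=0$ and $\kappa=0$. Then \eqref{qeq} becomes $PW=f_0=\pi_0W$, which is \eqref{prof2}. This gives $\cW\ne0$ with $W_0\in X^2$.

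\emph{Regularity.} If $W_0\in X^l$ with $l\ge2$, Lemma \ref{kernel}(1) gives $\nabla^jV\in L^\infty L^2$ for $2\le j\le l+1$. So $[\nabla^{l+1},V]\cW\in L^2$, and $W_0\in X^{l+1}$ by Lemma \ref{damp}(3).

\emph{Decay.} We normalize $V$ so that $H_{g_0}W_0=\mu W_0$. Then $f=(\xi\cdot\nabla+1-2i\mu)W_0\in H^\infty$. The formula $W_0=\int_0^1\theta^{-2i\mu}f(\theta\xi)\,d\theta$ shows that $W_0\in\dot H^{3/5}$, and hence $g_0\in L^\infty L^{5/2}$.

Since $\xi\cdot\nabla\nabla^jW_0\in L^2$ for $j\ge1$, the traces of $\nabla^jW_0$ on $|\xi|=R$ are $O(R^{-1/2})$ in $L^2$. Thus $\nabla|W_0|^2=O(|\xi|^{-1/2})$. This gradient also lies in $\ell^{9/7}L^\infty$, so its tails in $\ell^{13/10}L^\infty$ decay like a power. By Lemma \ref{kernel}(2), $g_0$ decays pointwise like a power. By interpolation and Lemma \ref{damp}(1), $[G]_R\le CR^{-c}$.

Apply Lemma \ref{damp}(2) to $e^{-i\mu\tau}(1-\chi(e^{-\tau/2}\xi/R))W_0$ on $0\le\tau\le\ln R$. The commutator with the cutoff is $O(1/R)$ in $H^2$, and \eqref{decay} follows.
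\end{proof}

\section{Cauchy problem for the auxiliary system}

From now on $\delta$ and the profile are fixed, constants may depend on them, and we return to the variables \eqref{uW}. A quantity is called negligible if it is $O(t^{-n})$ in $H^l$ for all $n$ and $l$.

We fix $r_0$ so small that $y_3>1+r_0$ in the cone $\mathcal C=\{|y-v|\le2r_0\}$, and that causally related points of $\mathcal C$ have times within a factor $2$. Let $\chi_0=\chi((y-v)/r_0)$ and
\[
\cG_0f(t,y)=\chi_0(y)\,\cG(\chi_0f)(t-e^{-t},y).
\]
The auxiliary system consists of \eqref{Weq} and \eqref{pots}, with the following specifications.
\begin{itemize}
\item $\cG$ is replaced by $\cG_0$, and the Fourier multiplier $\chi(-it^{-\sigma}\nabla)$, with $\sigma=10^{-4}$, is applied to $B$ and $\cV'$.
\item The phase solves $\cD\varphi=\cV_L+\mu$. Thus $\cV-\cD\varphi=S\nabla\cV-\mu$ and $(\cD+\frac12)s=\nabla\cV_L$.
\item The evolution starts at a large time $T$, with $W$ supported in $|y-v|\le\varrho_0=2T^{-1/4}$. For $t<T$ we put $j=0$ and extend $\rho$ by \eqref{cont}.
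\item Let $t_n=e^{\tau_n}=e^nT$ and $\varrho_{n+1}=\varrho_n+2t_n^{-1/4}$. At time $t_{n+1}$, we multiply $W$ by a smooth cutoff equal to $1$ for $|y-v|\le\varrho_n+t_n^{-1/4}$ and to $0$ for $|y-v|\ge\varrho_{n+1}$.
\end{itemize}
All these modifications will turn out to be negligible. Because of the delay, the system is solved by a succession of linear equations. It has a global solution, smooth in space, which depends continuously on the data.

Let $Y_0$ be the space of gradient fields $s\in L^\infty L^3$ with spectrum in the ball of radius $2$ and with $[s]_R\to0$. Put $\mathcal Z=X^2\times Y_0$, $s_0=s_{g_0}$ and $\mathsf z=(W-W_0,s-s_0)$. The data are
\begin{equation}\label{data}
(W,s)(\tau_0)=(\chi(\xi/T^{1/4})W_0,\,s_0)+e,
\end{equation}
where $e$ is small and lies in a fixed finite dimensional subspace of $C_c^\infty\times Y_0$. The charge $t^{-1/2}\|W\|_2^2$ is nonincreasing, and is $O(T^{-1/6})$ initially. In particular $\|W\|_2\le t^{1/4}$.

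On the intervals $I=[\tau_n,\tau_{n+1}]$ and $I'=[\tau_{n-1},\tau_{n+1}]$, mixed norms are computed in the frozen coordinates $\sqrt{t_n}(y-v)$, in which $\cD=\partial_\tau$. In $L^pL^q_IL^r$, the variables from outside to inside are $z$, $\tau$ and $x_\perp$. We put $f^\sharp=\sup_{I'}|f|$. Space derivatives commute with $\cG$ up to bounded factors $t/t_n$.

\begin{lemma}\label{wave}
For $p=2,3$,
\begin{equation}\label{G1}
\|\nabla\cG_0f\|_{L^\infty L^2_IL^p}+t^{-1/2}\|\cG_0f\|_{L^\infty L^2_IL^p}\le C\|f\|_{L^1L^2_{I'}\dot H^{1-2/p}} .
\end{equation}
Furthermore, on $I$,
\begin{equation}\label{G2}
\|\cG_0f\|_\infty\le C\min\Big(\|f^\sharp\|_{\ell^{9/7}L^\infty},\ t^{1/5}\|f^\sharp\|_{\ell^{9/5}L^\infty},\ t^{2/9}\sup_{I'}\|f\|_{W^{3,9/7}}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Only sources at times in $I'$ contribute. The planes $\Sigma_\lambda=\{x_3=\lambda t\}$ which meet $\mathcal C$ are uniformly spacelike. For $\psi=\Box^{-1}F$, the energy identity in $\{x_3\ge\lambda t\}$ gives
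\begin{equation}\label{flux}
\sup_\lambda\|\nabla_{t,x}\psi\|_{L^2(\Sigma_\lambda)}\le C\int\|tF\|_{L^2(\Sigma_\lambda)}\,d\lambda .
\end{equation}
We apply this to $|\np|^{1-2/p}\psi$. We recover $\psi$ itself by integrating $\partial_3\psi$ from the region ahead of $\mathcal C$, where $\psi=0$. This is \eqref{G1}.

By \eqref{Kir}, $|\cG_0f|$ is bounded by the convolution of $f^\sharp$ with the Mach kernel of velocity $y$, restricted to distances $O(\sqrt t)$. Lemma \ref{kernel}(2) gives the first two bounds in \eqref{G2}. The third follows from Kirchhoff's formula, since the integral of $|f|$ over a sphere is at most $C(\text{area})^{2/9}\|f\|_{W^{3,9/7}}$.
\end{proof}

\begin{lemma}\label{reg}
There are $d_0,c>0$ such that, for large $T$, the following holds as long as $\|\mathsf z\|_{\mathcal Z}\le d_0$, with constants independent of $T$.

(1) For all $l$, $W$ is bounded in $X^l$, $j$ is bounded in $W^{l,9/7}$, and $\nabla^lW$ is bounded in $L^2L^\infty_I(L^6\cap L^\infty)$. The potentials $B$ and $\cV'$ are $O(t^{-0.27})$ in $W^{l,\infty}$.

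(2) On $I$, the function $W$ is negligible in $|y-v|\ge\varrho_n+t_n^{-1/4}$.

(3) For $|\beta|\le2$,
\[
\|\partial^\beta(\nabla\cV-g[\rho])\|_{L^\infty L^2_IL^3}\le C\big(t^{-c}+\sup_{I'}\|\mathsf z\|_{\mathcal Z}^{3/2}\big).
\]
\end{lemma}

\begin{proof}
(1) Assume that $W$ is bounded in $X^{l-1}$, with $l\ge40$. Then
\[
\|j\|_{W^{l-8,9/7}}\le C(1+t^{1/4}\|B\|_{W^{l-8,\infty}}).
\]
By \eqref{cont}, the supremum in time of the same quantity bounds $\rho^\sharp$ in $\ell^{9/5}L^\infty$, and $(\nabla^j\rho)^\sharp$ in $\ell^{9/7}L^\infty$ for $1\le j\le l-13$. From \eqref{G2} and the frequency cutoff we obtain
\[
\|B\|_{W^{l+2,\infty}}+\|\cV'\|_{W^{l+2,\infty}}\le Ct^{-0.27}\big(1+t^{1/4}\sup_{I'}\|B\|_{W^{l-8,\infty}}\big).
\]
This closes for $l=40$ if $T$ is large, and for larger $l$ by induction. By \eqref{G2} again, $\nabla\cV$ is bounded in $W^{l-15,\infty}$.

Integrating \eqref{Weq} in $\tau$, we then bound $\nabla^jW$ in $L^2L^\infty_I(L^6\cap L^\infty)$ for $j\le l-16$. Consequently $\nabla^j\rho$ is bounded in $L^1L^2_{I'}L^2$ for $1\le j\le l-1$. By \eqref{G1}, $\nabla^j\cV$ is bounded in $L^\infty L^2_IL^2$ for $2\le j\le l$.

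The function $w=e^{-i\varphi}W$ satisfies
\[
\partial_\tau\|\nabla^lw\|_2+\tfrac14(2l-1)\|\nabla^lw\|_2\le\|[\nabla^l,\cV]w\|_2+Ct^{-0.02}(1+\|\nabla^lw\|_2).
\]
In the commutator, we put the derivatives of $\cV$ of order at most $l/2$ in $L^\infty$, and the others in $L^\infty L^2_IL^2$. It is then bounded in $L^2(I,L^2)$. Each cutoff at $t_{n+1}$ increases $\|\nabla^lw\|_2$ by at most a constant. So $W$ is bounded in $X^l$.

For $l=40$ and small $d_0$, interpolation improves the hypothesis $\|W-W_0\|_{X^{39}}\le1$, which therefore persists. Induction on $l$ completes the proof.

(2) Let $m(\theta)$ be the supremum over $I$ of the $L^2$ norm of $W$ in $|y-v|\ge\varrho_n+\theta t_n^{-1/4}$. We use \eqref{cont} with a cutoff of width $\theta t_n^{1/4}/2$ in the frozen coordinates, and interpolation with (1). This gives $m(\theta)\le C_{\theta,l}\,t^{-1/4}m(\theta/2)^{1-1/l}$. Iterate, with $l$ arbitrarily large.

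(3) Let $R=t_n^\sigma$ and $R'=t_n^{1/100}$. Split $\rho=\rho'+\rho''$, with $\rho'=\chi(\cdot/R)\rho$ in the frozen coordinates.

By \eqref{decay}, (1) and interpolation, the part of $W$ outside a ball of radius $R/C$ is $O(R^{-c}+\|\mathsf z\|^{3/4})$ in $X^6$. By \eqref{cont}, $\partial^\beta\rho''$ is bounded in $L^1L^\infty_{I'}\dot H^{1/3}$ by the square of this quantity, plus $O(t^{-0.02})$. We then apply \eqref{G1} and Lemma \ref{kernel}(1).

For $\rho'$ and $|\xi|\le R'$, we compare \eqref{Kir} with its limit. The arguments differ by $O(R'^2t^{-1/2})$, and the derivatives of $\rho'$ are Lipschitz in $(\tau,\xi)$. The difference is therefore $O(R'^4t^{-1/2})$. For $|\xi|\ge R'$, both terms are $O(R^3R'^{-1/2})$ pointwise and $O(R^2)$ in $L^\infty L^2_IL^2$. Hence they are $O(R^3R'^{-1/6})$ in the required norm.
\end{proof}

\begin{prop}\label{shoot}
There is $\nu>0$ such that, for all large $T$, some datum \eqref{data} gives a solution with $\|\mathsf z(\tau)\|_{\mathcal Z}\le d_0e^{-\nu(\tau-\tau_0)}$ for all $\tau\ge\tau_0$.
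\end{prop}

\begin{proof}
Replacing $(\nabla\cV,\cV',B)$ by $(g[\rho],0,0)$ gives an autonomous system with the stationary solution $(W_0,s_0)$. Let $\mathcal L$ be its linearization on the real space $\mathcal Z$. By Lemma \ref{kernel}(3), the terms containing $g[2\Re\overline W_0(W-W_0)]$ are compact. The rest is triangular, with a bounded off-diagonal term, and its diagonal entries are $-i(H_{g_0}-\mu)$ and $-\frac12(\xi\cdot\nabla+1)$.

The second entry generates a semigroup of norm $e^{-\tau/6}$ on $Y_0$. For the first, Lemma \ref{damp}(2) and $[G]_R\to0$ give
\[
\|W(\tau)\|_{X^2}\le Ce^{-\tau/20}\|W(0)\|_{X^2}+C\int_0^\tau\|W\|_{L^2(|\xi|\le R)}\,d\tau' ,
\]
and the last term is a compact seminorm of $W(0)$. A compact perturbation of the generator does not change the essential spectral radius of a semigroup \cite[Proposition IV.2.12]{EN}. So $\mathcal U=e^{\mathcal L}$ has essential spectral radius less than $1$.

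Choose a small $\nu>0$ such that the circle of radius $e^{-\nu}$ encloses the essential spectrum of $\mathcal U$ and avoids its spectrum. The spectral projection $\Pi$ on the exterior of that circle has finite rank. We let $e$ range over a subspace which $\Pi$ maps isomorphically onto its range.

On $I$, subtract from $s$ the solution of $(\cD+\frac12)s'=\chi(-i\nabla)(\nabla\cV-g[\rho])$ with $s'(\tau_n)=0$. By Lemma \ref{reg}(3), $s'$ is bounded in $Y_0$ by the right-hand side of that estimate. The same bound holds in $L^1(I,\mathcal Z)$ for the remaining error terms in the linearized equation. Here we use Lemma \ref{reg}(1), with interpolation for the derivative lost in the quadratic terms. The cutoff at $t_{n+1}$ is negligible. As long as $\|\mathsf z\|\le d_0$, Duhamel's formula therefore gives, on $I$,
\begin{equation}\label{step}
\|\mathsf z(\tau)-e^{(\tau-\tau_n)\mathcal L}\mathsf z(\tau_n)\|\le C\big(t^{-c}+\sup_{[\tau_{n-1},\tau]}\|\mathsf z\|^{3/2}\big).
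\end{equation}

Let $d<d_0/2$ be small. Put $m_n=\sup_{\tau\le\tau_{n+1}}e^{\nu(\tau-\tau_0)}\|\mathsf z(\tau)\|$ and
\[
r_n=\chi(m_n/d)\big(\mathsf z(\tau_{n+1})-\mathcal U\mathsf z(\tau_n)\big).
\]
Then $r_n$ is continuous in $e$, and $\|r_n\|\le C(T^{-c}+d^{3/2})e^{-3\nu n/2}$. By \eqref{decay}, $\mathsf z(\tau_0)=e+O(T^{-c})$. Brouwer's theorem gives $e=O(T^{-c}+d^{3/2})$ such that
\[
\Pi\mathsf z(\tau_0)=-\sum_{n\ge0}\mathcal U^{-n-1}\Pi r_n .
\]
Suppose that $n=0$ or $m_{n-1}\le d$. The discrete Duhamel formula, solved forward on the kernel of $\Pi$ and backward on its range, gives $\|\mathsf z(\tau_n)\|\le C(T^{-c}+d^{3/2})e^{-\nu n}$. Then \eqref{step} and continuity give $m_n\le d$, if $d$ is small and $T$ is large. The result follows by induction.
\end{proof}

\section{Final results for the original system}

We now prove Proposition \ref{main}, starting from the solution of Proposition \ref{shoot}. From here on, gradients are taken in the original variable $x$.

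\medskip\noindent\emph{The approximate solution.} On each interval $I$, we multiply $W$ by a function which interpolates linearly in $\tau$ between $\chi((y-v)/\varrho_{n+1})$ and the cutoff applied at $t_{n+1}$. We then multiply by a scalar so that the charge is constant, equal to its limit. By Lemma \ref{reg}(2), both changes are negligible. Let $u_a$ be the resulting function \eqref{uW}. It is continuous in time and supported in $|y-v|\le CT^{-1/4}$.

The current $t^{-2}(y\rho+t^{-1/2}j)$ satisfies the continuity equation up to a negligible error of mean zero. That error is the divergence of a negligible field supported in the same ball. Subtracting this field gives a current $J_a$ with $\partial_t|u_a|^2+\nabla\cdot J_a=0$. For $t<T$ we take the static density $|u_a(T)|^2$ and $J_a=0$.

Let $(A_{ea},A_a)$ be the retarded potentials of this conserved current. They satisfy the Lorenz condition. By Lemma \ref{reg}, the delay and the frequency cutoffs have a negligible effect. So $(u_a,A_{ea},A_a)$ solves \eqref{MS} up to negligible errors supported in $\mathcal C$. The potentials are bounded. As in the proof of \eqref{G2}, for $|\beta|\ge1$,
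\begin{equation}\label{Abd}
\|\partial^\beta(A_{ea},A_a)\|_\infty\le\frac Ct+C\int_T^t\frac{t'^{-3/2}}{t-t'}\Big(\frac{\min(t-t',t')^2}{t'}\Big)^{2/9}dt'\le\frac Ct .
\end{equation}

\medskip\noindent\emph{The correction from infinity.} Let $(u,A_e,A)$ be the exact solution with the same Cauchy data as the approximate one at time $t_n$. These data satisfy the constraints. Put $q=u-u_a$ and $\alpha=(A_e-A_{ea},A-A_a)$. We claim that, for each $l\ge3$ and each sufficiently large $N$,
\begin{equation}\label{boot}
\|q(t)\|_{H^l}\le t^{-N}\qquad\text{for }T_{l,N}\le t\le t_n,
\end{equation}
with $T_{l,N}$ independent of $n$. In the proof, constants may depend on $l$ but not on $N$, and $q,\alpha$ are extended by zero beyond $t_n$.

Assume \eqref{boot} on $[t,t_n]$. The wave energy inequality gives $\|\alpha\|_{H^l}+\|\partial_t\alpha_e\|_{H^l}\le Ct^{2-N}$. By the gauge condition, this also controls $\nabla\cdot(A-A_a)$ in $H^l$. Terms quadratic in $(q,\alpha)$ and the negligible errors thus contribute $O(t^{C-2N})$, and we omit them.

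Let $m$ be $t^{-1}$ times the supremum of $\sum_{|\beta|\le l+2}|\partial_\xi^\beta W|$ over unit balls in $\xi$. Then $|\partial^\beta u_a|\le Cm$ for $|\beta|\le l+1$, and $|(\nabla_{A_a}-iy)u_a|\le Ct^{-1/2}m$. We denote by $\|\cdot\|$ the $L^2$ norm on $[t,2t]\times\R^3$, and by $\|\cdot\|'$ that on $[t,4t]\times\R^3$. We denote by $|F|'$ the integral in \eqref{flux}, taken over the times $[t,4t]$.

The estimate \eqref{flux} also holds for the advanced solution. Together with Lemma \ref{reg}(1) it gives, for $F$ supported in $\mathcal C$,
\begin{equation}\label{adv}
\|m\nabla_{t,x}\Box^{-1}F\|+t^{-1}\|m\,\Box^{-1}F\|\le Ct^{-3/4}|F|',\qquad |mf|'\le Ct^{-3/4}\|f\|' .
\end{equation}
In particular $|mq|'\le CN^{-1/2}t^{-N-1/4}$. Let
\[
Q=\sup\ t^{N+1/2}\sum_{|\beta|\le l}\big(\|m\,\partial^\beta\alpha\|+\|m\,\partial^\beta\partial_t\alpha_e\|\big),
\]
where the supremum is over the bootstrap interval. The linear parts of the sources of $\alpha$ are
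\[
\rho_q=2\Re\bar u_aq,\qquad J_q=y\rho_q+j_q,\qquad j_q=\nabla\Im\bar u_aq+O(t^{-1/2}m|q|+m^2|\alpha|).
\]
By \eqref{adv}, the terms of $Q$ containing at least one derivative are at most $Ct^{-1/2}(1+Q)$. The contribution of $j_q$ to the undifferentiated term is at most $CN^{-1/2}+Ct^{-1/2}Q$.

For the contribution of $(1,y)\rho_q$, we write $\rho_q$ as a divergence $\nabla\cdot\mathbf p$. Let $\mathcal M$ be a compactly supported mollifier at scale $\sqrt t$. Then $(1-\mathcal M)\rho_q$ is the divergence of a field whose norm $|\cdot|'$ is at most $C\sqrt t\,|mq|'$. To $\mathcal M\rho_q$ we apply the continuity equation, in the form
\[
\rho_q(t,x)=\nabla\cdot\int_t^{t_n}(t'/t)^2\,j_q(t',xt'/t)\,dt' .
\]
The gradient in $j_q$ falls on the mollifier and costs $t^{-1/2}$. Summing over dyadic intervals, we find
\[
|\mathbf p|'\le Ct^{1/4-N}(N^{-1/2}+t^{-1/2}Q).
\]
Since $y\nabla\cdot\mathbf p=\nabla\cdot(y\otimes\mathbf p)-\mathbf p/t$, the estimate \eqref{adv} now gives $Q\le CN^{-1/2}$ for large $t$.

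By \eqref{Abd}, the $H^l$ energy inequality for the Schr\"odinger equation yields
\[
\|q(t)\|_{H^l}\le C\int_t^{t_n}\|q\|_{H^l}\frac{dt'}{t'}+CQ\,t^{-N}+o(t^{-N})\le\big(CN^{-1/2}+o(1)\big)t^{-N}.
\]
This proves \eqref{boot}.

By compactness as $n\to\infty$, and persistence of regularity, we obtain a smooth global solution of \eqref{MS} for which $q$ and $\alpha$ are negligible.

\medskip\noindent\emph{Part (1).} Since $u_a$ and the errors are supported in $\mathcal C$, we have for each $\gamma\ge1/2$
\[
\big|\partial_t\|\la x\ra^\gamma q\|_2\big|\le C\|\la x\ra^{\gamma-1}\nabla_Aq\|_2+O(t^{-\infty}),
\]
uniformly in $n$. Interpolating with the Sobolev norms and increasing $\gamma$ by steps of $1/2$, we find that $\la x\ra^\gamma q$ is negligible for every $\gamma$. Hence $u(t_0)\in\mathcal S$ for large $t_0$.

The sources of $\alpha$ then decrease rapidly in space and time, so the Cauchy data of $\alpha$ are in $\mathcal S$ by finite speed of propagation. Outside a ball, the field of $(A_{ea},A_a)$ is the Coulomb field of $|u_a(T)|^2$. The charge is $O(T^{-1/6})$, and $T$ is arbitrarily large.

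\medskip\noindent\emph{Part (2)} follows from Proposition \ref{shoot}, since $X^2\subset L^{18/5}\cap L^\infty$ and $|W_0|=|\cW|$.

\medskip\noindent\emph{Part (3).} Let $\nu_t=t^3|u(t,ty)|^2dy$. Up to negligible terms,
\[
\partial_t\int f\,d\nu_t=t^{-2}\int(\nabla f)(y)\cdot j\,d\xi ,
\]
and $j$ is bounded in $L^{9/7}(d\xi)$. So $\nu_t$ converges to a measure $\nu$ supported in $|y-v|\le CT^{-1/4}$. For $f=\chi((y-v)/\varrho)$, the right-hand side is $O(\varrho^{-1/3}t^{-5/3})$. Integrating from $t$ to infinity, with $\varrho=R/\sqrt t$, we obtain
\[
\nu\{|y-v|\le2R/\sqrt t\}\ge t^{-1/2}\Big(\int_{|\xi|\le R}|\cW|^2-CR^{-1/3}-o(1)\Big).
\]
Since $\cW\ne0$, the bracket has a positive limit if $R$ is fixed and large.

\medskip\noindent\emph{Part (4).} If \eqref{scat} holds, then $\nu=|w_+|^2dy$. If moreover $w_+\in L^3$, H\"older's inequality gives $\nu\{|y-v|\le\varrho\}=o(\varrho)$. This contradicts (3) and completes the proof of Proposition \ref{main}. \qed

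\end{document}
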